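\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[total={6.5in,9.5in},centering,includefoot,includehead]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tZ}{\widetilde{Z}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{QN}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Global shadowing and infra-nilmanifolds]{\bf Global shadowing characterizes \\ hyperbolic infra-nilmanifold automorphisms}
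\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Anosov diffeomorphism is conjectured to be topologically conjugate to a hyperbolic affine automorphism of an infra-nilmanifold. These algebraic examples have a strong global property: on the universal cover, every pseudo-orbit with bounded jumps stays at bounded distance from exactly one orbit. This makes them $\pi_1$-diffeomorphisms in the sense of Franks.

We prove the converse. A homeomorphism of a closed manifold with this shadowing property is conjugate to a hyperbolic affine infra-nilmanifold automorphism, and so is every $\pi_1$-diffeomorphism. No assumption is made on the fundamental group or on rates of expansion. We also determine which manifolds occur. An arbitrary infra-nilmanifold admits an Anosov diffeomorphism if and only if its rational Lie algebra has a derivation which commutes with the holonomy and has no eigenvalue with rational real part, and this condition is decidable.
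\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{Anosov} if $TM$ is the direct sum of two continuous $Df$-invariant subbundles, one uniformly contracted and the other uniformly expanded. Hyperbolic automorphisms of tori are the basic examples. Up to topological conjugacy, all known examples are hyperbolic affine automorphisms of infra-nilmanifolds. The classification problem posed by Smale \cite{Sma} therefore has two parts: to decide whether there are other examples, and to decide which infra-nilmanifolds occur.

For expanding maps the analogue of the first part is settled. Expansion forces the fundamental group to have polynomial growth, and Gromov's theorem \cite{Gro81} makes it virtually nilpotent. For Anosov diffeomorphisms the classification is known in codimension one and on nilmanifolds \cite{Fra,New,Man}. In arbitrary codimension, polynomial growth has been obtained from quantitative hypotheses, such as a pinched spectrum in the work of Brin and Manning \cite{BM} and of Nekrashevych \cite{Nek}, or a global product structure with polynomial bounds in the work of Hammerlindl \cite{Ham}.

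In 1970, Franks \cite{Fra} isolated a purely qualitative property of the algebraic examples: every system with a compatible action on the fundamental group maps to them in a unique way. He called maps with this property \emph{$\pi_1$-diffeomorphisms}. To our knowledge it has remained open whether there are non-algebraic ones; we refer to Gromov \cite{Gro12} for the circle of problems around this form of stability. In this paper we show that there are none.

The second part of the problem has been solved for several classes. These include flat manifolds \cite{Por}, nilmanifolds of dimension at most $8$ \cite{LW,Der16}, and infra-nilmanifolds modeled on free nilpotent Lie groups \cite{DD}. The case of nilmanifolds associated to graphs \cite{DaM} was extended to infra-nilmanifolds by Der\'e and Mainkar \cite{DeM}, whose paper was our starting point, and to other rational forms by Der\'e and Witdouck \cite{DW}. The general case is listed as open in \cite{Spa}, even for nilmanifolds. We give a criterion which applies to every infra-nilmanifold.

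The statements need two definitions. Let $f$ be a homeomorphism of a closed connected Riemannian manifold $M$, and let $F$ be a lift to the universal cover $\tM$. A sequence $(x_i)_{i\in\Z}$ in $\tM$ is an \emph{$r$-pseudo-orbit} if $d(Fx_i,x_{i+1})\le r$ for all $i$, and a \emph{pseudo-orbit} if this holds for some $r$. A point $x$ is a \emph{shadow} of the sequence if $\sup_i d(F^ix,x_i)<\infty$. Adapting the terminology of \cite{Han}, we say that $f$ has \emph{unique global shadowing} if every pseudo-orbit has exactly one shadow. This depends neither on the metric nor on the lift, and it is invariant under topological conjugacy.

For the second definition, all spaces have base points and all maps and homotopies preserve them. We call $f$ a \emph{$\pi_1$-homeomorphism} if the following holds. For every homeomorphism $g$ of a compact connected CW complex $Y$ and every map $h:Y\to M$ with $f_*h_*=h_*g_*$ on $\pi_1(Y)$, there is a unique map $h'$ homotopic to $h$ with $fh'=h'g$. The $\pi_1$-diffeomorphisms of Franks are the diffeomorphisms with this property.

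\begin{theorem}\label{thm:main}
For a homeomorphism $f$ of a closed connected smooth manifold, the following are equivalent.
\begin{enumerate}
\item The map $f$ has unique global shadowing.
\item The map $f$ is a $\pi_1$-homeomorphism, with some fixed point as base point.
\item The map $f$ is topologically conjugate to a hyperbolic affine infra-nilmanifold automorphism.
\end{enumerate}
\end{theorem}

That (3) implies (1) and (2) goes back to Franks, and the content of the theorem lies in the converses. The implication from (1) to (3) holds for much more general spaces than manifolds, see Theorem \ref{thm:model}. For Anosov diffeomorphisms one does not even have to assume that shadows exist.

\begin{theorem}\label{thm:anosov}
An Anosov diffeomorphism with lift $F$ is topologically conjugate to a hyperbolic affine infra-nilmanifold automorphism if and only if there is a function $C:[0,\infty)\to[0,\infty)$ with $C(0)=0$ such that every shadow $x$ of an $r$-pseudo-orbit $(x_i)$ satisfies $\sup_i d(F^ix,x_i)\le C(r)$.
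\end{theorem}

We do not prove that every Anosov diffeomorphism has such a bound, so the conjecture that all of them are algebraic remains open. Theorem \ref{thm:anosov} reduces it to an a priori estimate in which the function $C$ may grow arbitrarily fast. Our last result identifies the manifolds in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:which}
Let $\Gamma\backslash N$ be an infra-nilmanifold with rational holonomy representation $\rho:H\to\Aut(\n^\Q)$. The following are equivalent.
\begin{center}
The infra-nilmanifold $\Gamma\backslash N$ carries an Anosov diffeomorphism.\\
$\Updownarrow$\\
Some derivation of $\n^\Q$ commutes with $\rho(H)$ and has no eigenvalue with rational real part.
\end{center}
There is an algorithm which decides this from the structure constants of $\n^\Q$ and the matrices $\rho(h)$.
\end{theorem}

The main step towards Theorem \ref{thm:main} is to show that $\pi_1(M)$ is virtually nilpotent, and we do this without estimating its growth. Shadowing implies that pseudo-orbits with large jumps have no more complexity than true orbits. In algebraic terms, $f_*$ has finite algebraic entropy. It turns out that this property can replace polynomial growth in the scheme of Gromov's proof: it makes a rescaled limit of the group locally compact, and it makes the resulting kernels finitely generated.

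Section \ref{sec:prelim} collects the facts we need on infra-nilmanifolds and shadows. Section \ref{sec:entropy} is purely group-theoretic and proves a criterion for virtual nilpotence, which Section \ref{sec:main} applies to maps with unique global shadowing. In Section \ref{sec:appl} we treat $\pi_1$-homeomorphisms and prove Theorems \ref{thm:anosov} and \ref{thm:which}. Section \ref{sec:open} contains two open questions.

\section{Infra-nilmanifolds and global shadowing}\label{sec:prelim}

In this section we recall the algebraic examples and derive the first consequences of unique global shadowing.

\subsection{Infra-nilmanifolds}

Let $N$ be a connected and simply connected nilpotent Lie group with Lie algebra $\n$, and write $\Aff(N)=N\rtimes\Aut(N)$. An \emph{almost-crystallographic group} is a discrete cocompact subgroup $\Gamma\le N\rtimes H$, where $H\le\Aut(N)$ is finite. We assume that $\Gamma$ projects onto $H$, and we give $N$ a Riemannian metric invariant under $N\rtimes H$. If $\Gamma$ acts freely on $N$, then $\Gamma\backslash N$ is an \emph{infra-nilmanifold}. An affine map $\alpha(x)=aL(x)$ which normalizes $\Gamma$ induces an \emph{affine automorphism} of $\Gamma\backslash N$. It is \emph{hyperbolic} if $L$ has no eigenvalue of absolute value $1$ on $\n$.

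\begin{theorem}[see \cite{Dek96,LR}]\label{thm:bieb}
The quotient of a finitely generated virtually nilpotent group by its maximal finite normal subgroup is isomorphic to an almost-crystallographic group. Every automorphism of an almost-crystallographic group $\Gamma\le\Aff(N)$ is conjugation by an element of $\Aff(N)$.
\end{theorem}

The $\Q$-span $\n^\Q$ of $\log(\Gamma\cap N)$ is a rational Lie algebra. The group $\exp(\n^\Q)\Gamma$ is a split extension of $H$ by $\exp(\n^\Q)$, and a splitting defines the \emph{rational holonomy representation} $\rho:H\to\Aut(\n^\Q)$. An automorphism of $\n^\Q$ is \emph{integer-like} if its eigenvalues are algebraic units.

\begin{theorem}[\cite{DV,Dek12}]\label{thm:DV}
An infra-nilmanifold has an Anosov diffeomorphism if and only if it has a hyperbolic affine automorphism, if and only if $\n^\Q$ has a hyperbolic integer-like automorphism commuting with $\rho(H)$.
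\end{theorem}

The following lemma is classical and gives the implication from (3) to (1) in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:affine}
Every pseudo-orbit of a hyperbolic affine map $\alpha(x)=aL(x)$ of $N$ has exactly one shadow.
\end{lemma}

\begin{proof}
Write $x_{i+1}=\alpha(x_i)e_i$ with $(e_i)$ bounded. The sequence $(x_iu_i)$ is an orbit exactly when $L(u_i)u_{i+1}^{-1}=e_i$ for all $i$, so we must show that this equation has a unique bounded solution. For abelian $N$ this follows by summing geometric series on the stable and unstable subspaces. In general, solve the equation modulo the center by induction, and lift the solution to a bounded sequence $(v_i)$. Putting $u_i=v_iz_i$ leaves an equation of the same form for a bounded sequence $(z_i)$ in the center.
\end{proof}

\subsection{Models and shadows}

Let $\Gamma$ be a finitely generated group and let $\phi\in\Aut(\Gamma)$.

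\begin{definition}
A \emph{model} of $(\Gamma,\phi)$ is a nonempty proper metric space $X$ with a properly discontinuous cocompact isometric action of $\Gamma$, together with a homeomorphism $F$ of $X$ satisfying $F(\gamma x)=\phi(\gamma)F(x)$.
\end{definition}

The main example is $(\tM,F)$ with $\Gamma=\pi_1(M)$. Pseudo-orbits, shadows and unique global shadowing are defined for models as in the introduction.

For a finite set $S\subset\Gamma$, an \emph{$S$-chain} is a sequence $g=(g_i)_{i\in\Z}$ in $\Gamma$ whose \emph{jumps} $\phi(g_{i-1})^{-1}g_i$ lie in $S$. A chain is determined by $g_0$ and its jumps, and these can be prescribed arbitrarily. The group $\Gamma$ acts on chains by $(\gamma g)_i=\phi^i(\gamma)g_i$, without changing the jumps. For $o\in X$, the sequence $(g_io)$ is an $r$-pseudo-orbit with $r=\max_{s\in S}d(Fo,so)$.

Conversely, fix a compact set $\D$ with $\Gamma\D=X$. An \emph{itinerary} of an $r$-pseudo-orbit $(x_i)$ is a sequence $(h_i)$ in $\Gamma$ with $x_i\in h_i\D$. It is an $S_r$-chain for the finite set
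\[ S_r=\{s\in\Gamma \mid d(F\D,s\D)\le r\}. \]
An itinerary of a point means an itinerary of its orbit, and is thus an $S_0$-chain.

\begin{lemma}\label{lem:exp}
Assume that no pseudo-orbit has two shadows. For all $R,\varepsilon>0$ there is an integer $m(R,\varepsilon)\ge1$ such that $d(x,y)\le\varepsilon$ whenever $d(F^ix,F^iy)\le R$ for all $|i|\le m(R,\varepsilon)$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $(x_m,y_m)$ for every $m$ and translate them so that $x_m\in\D$. A limit is a pair of distinct points which shadow the same orbit.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $(X,F)$ be a model with unique global shadowing.
\begin{enumerate}
\item Exactly one point $p$ has a bounded orbit, and $Fp=p$.
\item For every $r$ there is $C(r)$ such that each $r$-pseudo-orbit stays within $C(r)$ of the orbit of its shadow.
\item If $r$-pseudo-orbits converge termwise, then their shadows converge to the shadow of the limit.
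\item If $(X',F')$ is another model of $(\Gamma,\phi)$ with unique global shadowing, then there is a $\Gamma$-equivariant homeomorphism $X\to X'$ conjugating $F$ to $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points with bounded orbit are the shadows of a constant sequence, which gives (1).

By passing to itineraries, it suffices to prove (2) for the sequences $(g_ip)$, where $g$ is an $S$-chain and $S$ is fixed. Choose an $S$-chain $g^*$ whose sequence of jumps contains every finite word in $S$. Let $x^*$ be the shadow of $(g_i^*p)$, and put $C=\sup_i d(F^ix^*,g_i^*p)$. Given $g$ and $m$, there are $k\in\Z$ and $\gamma\in\Gamma$ with $g_i=\phi^i(\gamma)g^*_{i+k}$ for $|i|\le m$. The point $x_m=\gamma F^kx^*$ then satisfies $d(F^ix_m,g_ip)\le C$ for $|i|\le m$. A limit point of $(x_m)$ satisfies this for all $i$, and so it is the shadow.

In (3) the shadows form a bounded sequence by (2), and each of its limit points is a shadow of the limit.

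For (4), fix $o'\in X'$ and let $\Theta(x)$ be the shadow of $(h_io')$, where $h$ is an itinerary of $x$. Two itineraries of $x$ differ on the right by elements of a finite set, so $\Theta$ is well defined. By uniqueness of shadows it is equivariant, it satisfies $\Theta F=F'\Theta$, and the same construction from $X'$ to $X$ gives its inverse. If $x_k\to x$, then along a subsequence the itineraries of $x_k$ converge termwise to an itinerary of $x$. Hence $\Theta$ is continuous by (3), and so is its inverse.
\end{proof}

\section{Automorphisms of finite algebraic entropy}\label{sec:entropy}

In this section we prove a criterion for virtual nilpotence in terms of three invariants of an automorphism $\phi$ of a finitely generated group $K$. Generating sets are always finite, symmetric and contain $1$.

For a finite set $S\subset K$, write
\[ T_j(S)=S\,\phi(S)\cdots\phi^{j-1}(S). \]
We say that $\phi$ is \emph{$\kappa$-bounded} if for every finite $S$ there is $c_S$ with $|T_j(S)|\le c_S\kappa^j$ for all $j\ge1$. The point is that $\kappa$ does not depend on $S$. Such a $\kappa$ exists exactly when the algebraic entropy of $\phi$ is finite, see \cite{DGB}. The property passes to $\phi$-invariant subgroups.

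The \emph{Reidemeister number} $R(\phi)$ is the number of classes of the relation $\gamma\sim\phi(h)^{-1}\gamma h$ on $K$.

Finally, let $|\cdot|$ be the word length for a generating set $S$, and put $\Delta_n=\max_{s\in S}|\phi^n(s)|$. This sequence is submultiplicative. The \emph{stretch factor} $\lambda(\phi)=\lim\Delta_n^{1/n}=\inf\Delta_n^{1/n}$ does not depend on $S$.

\begin{theorem}\label{thm:alg}
Let $\Gamma$ be a finitely generated group and $\phi\in\Aut(\Gamma)$. Assume that there are $\kappa\ge1$ and $\lambda_0>1$ such that
\begin{enumerate}
\item[(A)] the automorphism $\phi$ is $\kappa$-bounded,
\item[(B)] $R(\phi^n)\le\kappa^n$ for all $n\ge1$, and
\item[(C)] $\lambda(\phi|_K)\ge\lambda_0$ for every infinite finitely generated subgroup $K\le\Gamma$ with $\phi(K)=K$.
\end{enumerate}
Then $\Gamma$ is virtually nilpotent.
\end{theorem}

\subsection{Amenability and commutator subgroups}

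We begin with two consequences of (A) alone.

\begin{lemma}\label{lem:amen}
A finitely generated group with a $\kappa$-bounded automorphism is amenable.
\end{lemma}

\begin{proof}
Let $S$ be a generating set and $m\ge1$. There is $j$ with $|T_{j+1}(S^m)|\le2\kappa|T_j(S^m)|$. For $T=\phi(T_j(S^m))$ this says that $|S^mT|\le2\kappa|T|$. Hence $|S^{i+1}T|\le(2\kappa)^{1/m}|S^iT|$ for some $i<m$. As $m\to\infty$, these sets $S^iT$ form a F\o lner sequence.
\end{proof}

A \emph{path} in $K$ is a finite sequence $(v_i)$ with $v_i^{-1}v_{i+1}\in S$. Let $\Sigma(K)$ be the set of nonzero homomorphisms $\omega:K\to\R$ such that any two elements of $\{\omega\ge0\}$ are joined by a path inside this set. We use two results of Bieri, Neumann and Strebel \cite{BNS}, see also \cite{Str}. First, $\Sigma(K)$ does not depend on $S$, and is therefore invariant under $\Aut(K)$. Second, if $\Sigma(K)$ contains every nonzero homomorphism, then $[K,K]$ is finitely generated.

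\begin{proposition}\label{prop:comm}
If a finitely generated group $K$ has a $\kappa$-bounded automorphism $\phi$, then $[K,K]$ is finitely generated.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of homomorphisms $\omega\notin\Sigma(K)$ with $\max_{s\in S}\omega(s)=1$. We assume that $\Omega\neq\emptyset$ and derive a contradiction. For $\omega\in\Omega$, let $\omega'\in\Omega$ be the normalized positive multiple of $\omega\circ\phi$. The \emph{floor} of a path is the minimum of $\omega$ on it.

Fix $\omega\in\Omega$ and $t\in S$ with $\omega(t)=1$. We first recall the standard argument which gives $y\in S$ such that
\begin{equation}\label{eq:branch}
\omega(y)\ge0 \quad\text{and no path from $t$ to $yt$ has positive floor.}
\end{equation}
Suppose that no such $y$ exists. Then for every $y\in S$ there is a path $\pi_y$ from $t$ to $yt$ with floor greater than $\min(0,\omega(y))$. Indeed, if $\omega(y)<0$ we can take the reverse of $y\pi_{y^{-1}}$. Let $\delta>0$ be the smallest of these finitely many excesses. Consider a path from $1$ to $g$ with $\omega(g)\ge0$ and with floor $\mu<0$. Replace each step $(v,vy)$ by $v\pi_y$, and add the steps $(1,t)$ and $(gt,g)$. The new path from $1$ to $g$ has floor at least $\min(0,\mu+\delta)$. Repeating this shows that $\omega\in\Sigma(K)$, which is false.

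Now fix an integer $b>\max_{s\in S}|\phi(s)|$. Let $P(\omega)\subset Q(\omega)$ be the sets of endpoints of paths from $1$ with floor $\ge0$ and with floor $>-b$, respectively. Applying $\phi$ to a path and filling in each step by fewer than $b$ steps, we get
\begin{equation}\label{eq:PQ}
\phi(P(\omega'))\subset Q(\omega).
\end{equation}
Put $u_0=t^b$ and $u_1=yt^b$. Both lie in $P(\omega)$ and satisfy $\omega(u_i)\ge b$, so $u_iQ(\omega)\subset P(\omega)$. These two sets are disjoint. Indeed, a common element $w$ would give a path with positive floor running from $t$ through $t^b$, $w$ and $yt^b$ to $yt$, against \eqref{eq:branch}.

It follows that, as $u$ ranges over the $2^k$ words of length $k\ge1$ in $u_0$ and $u_1$, the sets $uQ(\omega)$ are pairwise disjoint subsets of $P(\omega)$. All these words lie in $B=S^{k(b+1)}$, which does not depend on $\omega$. Since $T_{j+1}(B)=B\,\phi(T_j(B))$, inclusion \eqref{eq:PQ} gives
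\[ |P(\omega)\cap T_{j+1}(B)|\ge2^k\,|P(\omega')\cap T_j(B)| \]
for all $\omega\in\Omega$ and $j\ge0$, where $T_0(B)=\{1\}$. Hence $|T_j(B)|\ge2^{kj}$ for all $j$. This is impossible once $2^k>\kappa$.
\end{proof}

\subsection{Polycyclic quotients}

A \emph{length function} on $K$ is a map $\nu:K\to[0,\infty)$ with $\nu(1)=0$, $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\le\nu(g)+\nu(h)$. In the next proof we build a limit action on which $\phi$ is a homothety, as Paulin does for hyperbolic groups in \cite{Pau}, using a series in the manner of Patterson \cite{Pat}. We then pass to a Lie group as in \cite{Gro81}.

\begin{proposition}\label{prop:quot}
Let $K$ be finitely generated and let $\phi\in\Aut(K)$ be $\kappa$-bounded with $\lambda=\lambda(\phi)>1$. Then there are a finitely generated characteristic subgroup $K^*$ with $K/K^*$ virtually polycyclic, and a nonzero length function $\nu$ on $K$ which vanishes on $K^*$ and satisfies $\nu\circ\phi=\lambda\nu$.
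\end{proposition}

\begin{proof}
\emph{The length function.} For $t>\lambda$ put
\[ W(t)=\sum_{s\in S}\sum_{n\ge0}|\phi^n(s)|\,t^{-n},\qquad \nu_t(g)=\frac1{W(t)}\sum_{n\ge0}|\phi^n(g)|\,t^{-n}. \]
These series converge, and $W(t)\to\infty$ as $t\to\lambda$ because $\Delta_n\ge\lambda^n$. Each $\nu_t$ is a length function with $\sum_{s\in S}\nu_t(s)=1$, so $\nu_t(g)\le|g|$. Moreover $\nu_t(\phi(g))=t\nu_t(g)-t|g|/W(t)$. A pointwise limit along a sequence $t\to\lambda$ is a nonzero length function $\nu$ with $\nu\circ\phi=\lambda\nu$.

\emph{Local compactness.} Give $K$ the pseudometric $\nu(g^{-1}h)$. Let $\varepsilon>0$ and choose $n$ with $2/(\lambda^n-1)\le\varepsilon$. Let $A$ be a finite subset of the unit ball whose elements have mutual distances greater than $\varepsilon$. We claim that the $|A|^j$ products
\[ a_0\,\phi^{-n}(a_1)\cdots\phi^{-n(j-1)}(a_{j-1}),\qquad a_i\in A, \]
are distinct. If two of them were equal, then cancelling the common initial factors and applying a power of $\phi$ would give $aw=a'w'$, with $a\ne a'$ in $A$ and $\nu(w),\nu(w')\le1/(\lambda^n-1)$. This contradicts $\nu(a^{-1}a')>\varepsilon$.

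Inverting the products and applying $\phi^{n(j-1)}$ puts them in $T_{nj}(A^{-1}\cup\{1\})$. Letting $j\to\infty$ gives $|A|\le\kappa^n$. So the unit ball is totally bounded, and by applying $\phi$ the same holds for every ball. Hence the completion $E$ of the associated metric space is proper.

\emph{The Lie group.} Let $o\in E$ be the image of $1$, and let $G$ be the closure of the image of $K$ in the isometry group of $E$. By the Arzel\`a--Ascoli theorem the sets $G(\varepsilon)=\{g\in G\mid d(go,o)\le\varepsilon\}$ are compact, and $G$ is locally compact. Let $G^0$ be its identity component. In the totally disconnected locally compact group $G/G^0$, every compact subgroup lies in a compact open subgroup. Apply this to the image of the stabilizer $G(0)$, and let $U\le G$ be the preimage of the resulting subgroup. As $U$ is open and contains $G(0)$, it contains $G(\varepsilon)$ for some $\varepsilon>0$. So for large $n$ it contains the image of $\phi^{-n}(S)$, which generates $K$. Since $U$ is closed, $U=G$ and $G/G^0$ is compact.

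By the Gleason--Yamabe theorem \cite{MZ}, there is then a compact normal subgroup $V\le G$ such that $G/V$ is a Lie group with finitely many components. The image of $K$ under the adjoint representation of $G/V$ is amenable by Lemma \ref{lem:amen}, and hence virtually solvable by the Tits alternative \cite{Tit}. On the identity component the adjoint representation has abelian kernel. So some subgroup $K_1\le K$ of finite index has solvable image in $G/V$, and we may take $K_1$ characteristic.

Let $K^*$ be a term of the derived series of $K_1$ which maps into $V$. By repeated use of Proposition \ref{prop:comm}, all terms of this series are finitely generated. Hence $K^*$ is finitely generated and $K_1/K^*$ is polycyclic. Finally, $\nu$ is bounded on $K^*$ because $V$ is compact. As $\phi(K^*)=K^*$ and $\lambda>1$, it vanishes there.
\end{proof}

\subsection{Virtual nilpotence}

The first assertion of the next lemma is known, see \cite{Der22}. We include a short proof.

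\begin{lemma}\label{lem:poly}
Let $Q$ be virtually polycyclic and let $\psi\in\Aut(Q)$ satisfy $R(\psi^n)\le\kappa^n$ for all $n\ge1$. Then $Q$ has a characteristic torsion-free nilpotent subgroup $\Lambda$ of finite index. The eigenvalues $\mu_1,\dots,\mu_k$ of $\psi$ on the Mal'cev Lie algebra of $\Lambda$ are different from $1$ and satisfy $\prod_i\max(1,|\mu_i|)\le\kappa$.
\end{lemma}

\begin{proof}
The classes counted by $R(\psi^n)$ are the orbits of an action of $Q$. Hence every $\psi$-invariant subgroup $P$ of finite index satisfies
\begin{equation}\label{eq:index}
R(\psi^n|_P)\le[Q:P]\,\kappa^n.
\end{equation}
Take a characteristic polycyclic subgroup $P$ of finite index, and let $A_1,\dots,A_l$ be the factors of its derived series. By the Lie--Kolchin theorem, a characteristic subgroup $P_1\le P$ of finite index acts by triangular matrices on $\bigoplus_i A_i\otimes\C$. The diagonal characters $\chi:P_1\to\C^*$ are the composition factors of this representation, so $\psi$ permutes them. Thus $\chi\circ\psi^n=\chi$ for some $n\ge1$. Then $\chi$ is constant on the classes counted by $R(\psi^n|_{P_1})$, and it has finite image by \eqref{eq:index}. So a subgroup of finite index acts unipotently on each $A_i\otimes\C$ and trivially on the torsion of each $A_i$. Such a subgroup is nilpotent, and the existence of $\Lambda$ follows.

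For a finitely generated torsion-free nilpotent group, $R(\psi^n|_\Lambda)$ equals $\prod_i|1-\mu_i^n|$ if this product is nonzero, and is infinite otherwise, see \cite{Rom}. So \eqref{eq:index} gives $\mu_i\ne1$ and $\prod_i|1-\mu_i^n|\le[Q:\Lambda]\kappa^n$. Take $n$-th roots and let $n\to\infty$ along a sequence on which $\mu_i^n\to\mu_i$ for all $i$ with $|\mu_i|=1$. This gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Put $K_0=\Gamma$. As long as $K_i$ is infinite, (A) and (C) allow us to apply Proposition \ref{prop:quot} to it. This gives $K_{i+1}=K_i^*$ and a nonzero length function $\nu_i$ on $K_i/K_{i+1}$ with $\nu_i\circ\phi=\lambda_i\nu_i$, where $\lambda_i\ge\lambda_0$. All $K_i$ are finitely generated and characteristic in $\Gamma$.

Suppose that $K_m$ is defined. The group $Q=\Gamma/K_m$ is virtually polycyclic, and (B) passes to quotients. Let $\Lambda\le Q$ be given by Lemma \ref{lem:poly}, and let $L$ be the automorphism induced by $\phi$ on its Mal'cev Lie algebra. Let $N_i$ be the real Mal'cev completion of $\Lambda_i=\Lambda\cap(K_i/K_m)$, with Lie algebra $\n_i$.

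Fix $i<m$. The function $\nu_i$ is unbounded and $\Lambda_i/\Lambda_{i+1}$ has finite index in $K_i/K_{i+1}$. So $\nu_i(\gamma)>0$ for some $\gamma\in\Lambda_i/\Lambda_{i+1}$. The natural map $\Lambda_i/\Lambda_{i+1}\to N_i/N_{i+1}$ has finite kernel and its image is a uniform lattice, so it is a quasi-isometry. Write the image of $\gamma$ as $\exp(v)$. Since $\nu_i$ is at most a multiple of the word length, there is a constant $c$ with
\[ \lambda_i^n\nu_i(\gamma)=\nu_i(\phi^n(\gamma))\le c\,d(1,\exp(L^nv))+c\le c\,\|L^nv\|+c \]
for all $n\ge0$. Therefore $L$ has an eigenvalue of absolute value at least $\lambda_0$ on $\n_i/\n_{i+1}$.

Lemma \ref{lem:poly} now gives $\lambda_0^m\le\kappa$, so the construction stops with a finite group $K_m$. Then $\Gamma$ is virtually polycyclic, and by Lemma \ref{lem:poly} it is virtually nilpotent.
\end{proof}

\section{Homeomorphisms with unique global shadowing}\label{sec:main}

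In this section $(X,F)$ is a model of $(\Gamma,\phi)$ with unique global shadowing and with fixed point $p$. For a chain $g$, let $\sh(g)$ denote the shadow of $(g_ip)$. By uniqueness, $\sh(\gamma g)=\gamma\sh(g)$, and the shifted chain $(g_{i+1})$ has shadow $F\sh(g)$. By Lemma \ref{lem:basic}, for every finite $S$ there is $C_S$ such that all $S$-chains satisfy
\begin{equation}\label{eq:CS}
d(F^i\sh(g),g_ip)\le C_S\quad\text{for all } i\in\Z.
\end{equation}
We first verify the three hypotheses of Theorem \ref{thm:alg}.

\subsection{Counting itineraries}

\begin{proposition}\label{prop:AB}
Conditions \textup{(A)} and \textup{(B)} hold with $\kappa=|S_0|$.
\end{proposition}

\begin{proof}
Write $T_j'(S)=\phi^{j-1}(S)\cdots\phi(S)S$, so that $T_j(S)^{-1}=T'_j(S^{-1})$. Every itinerary $h$ of a point satisfies $h_j\in\phi^j(h_0)T_j'(S_0)$, and $|T'_j(S_0)|\le\kappa^j$.

Let $S$ be finite. Each element of $T'_j(S)$ is the term $g_j$ of an $S$-chain $g$ with $g_0=1$. Let $h$ be an itinerary of $\sh(g)$. By \eqref{eq:CS}, all $h_i^{-1}g_i$ lie in the finite set $E=\{e\in\Gamma\mid d(ep,\D)\le C_S\}$. Hence
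\[ T'_j(S)\subset\phi^j(E^{-1})\,T'_j(S_0)\,E, \]
and $|T'_j(S)|\le|E|^2\kappa^j$. This proves (A).

Let $\gamma\in\Gamma$ and $n\ge1$. Consider the chain $g$ with $g_0=1$ whose jump $\phi(g_{i-1})^{-1}g_i$ is $\gamma$ if $n$ divides $i$, and $1$ otherwise. The chains $(g_{i+n})$ and $\gamma g$ have the same jumps and agree at $i=0$, so they are equal. Thus $x=\sh(g)$ satisfies $F^nx=\gamma x$, and it has an itinerary with $h_n=\gamma h_0$. This gives $\phi^n(h_0)^{-1}\gamma h_0\in T'_n(S_0)$, which proves (B).
\end{proof}

\subsection{Exponential stretching}

The last hypothesis comes from the uniqueness of shadows. The halving step in the proof is the one behind the adapted metrics for expansive maps, see \cite{Fat}. Put $m_0=m(2,1)$, in the notation of Lemma \ref{lem:exp}.

\begin{proposition}\label{prop:C}
Condition \textup{(C)} holds with $\lambda_0=2^{1/m_0}$.
\end{proposition}

\begin{proof}
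Write $x\approx_k y$ if $d(F^ix,F^iy)\le1$ for all $i\le k$. By Lemma \ref{lem:exp},
\begin{equation}\label{eq:halving}
x\approx_ky\approx_kz\quad\Longrightarrow\quad x\approx_{k-m_0}z.
\end{equation}
Let $K\neq 1$ be a subgroup with $\phi(K)=K$ and with generating set $S$. Suppose that $\Delta=\max_{s\in S}|\phi^n(s)|$ satisfies $\Delta<2^{n/m_0}$ for some $n\ge1$. We must show that $K$ is finite.

Fix $\gamma\in S$. We define paths $(v_{j,l})_{0\le l\le\Delta^j}$ in $K$ from $1$ to $\phi^{nj}(\gamma)$. For $j=0$ take the path $(1,\gamma)$. Given the $j$-th path, put $v_{j+1,\Delta l}=\phi^n(v_{j,l})$ and join each two consecutive such points by exactly $\Delta$ steps. This is possible because $1\in S$.

Fix $j$. For $0\le l\le\Delta^j$ and $0\le k\le j$, put $a_k^l=v_{k,\lfloor l/\Delta^{j-k}\rfloor}$. By construction
\[ a_0^l\in S,\qquad a_{k+1}^l\in\phi^n(a_k^l)S^\Delta,\qquad a_k^{l+1}\in a_k^lS. \]
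So we obtain an $S^\Delta$-chain $g^l$ by setting
\[ g^l_i=\begin{cases}
1&\text{if } i<0,\\
\phi^{i-nk}(a^l_k)&\text{if } nk\le i<n(k+1)\text{ with } 0\le k<j,\\
\phi^{i-nj}(a^l_j)&\text{if } i\ge nj.
\end{cases} \]
For $i\le nj$, the element $(g_i^l)^{-1}g_i^{l+1}$ lies in $S\cup\phi(S)\cup\dots\cup\phi^{n-1}(S)$. By \eqref{eq:CS}, the points $x_l=\sh(g^l)$ therefore satisfy $d(F^ix_l,F^ix_{l+1})\le R$ for all $i\le nj$, where $R$ does not depend on $j$ or $l$. Hence
\[ x_l\approx_{nj-m(R,1)}x_{l+1}\qquad\text{for } 0\le l<\Delta^j. \]
The first of these points is $x_0=p$. The last one is the shadow $q$ of the chain which equals $1$ for $i<0$ and $\phi^i(\gamma)$ for $i\ge0$. It does not depend on $j$.

Now discard every other point and apply \eqref{eq:halving}. After $\lceil j\log_2\Delta\rceil$ such steps we find that $p\approx_kq$ for
\[ k=nj-m(R,1)-m_0\lceil j\log_2\Delta\rceil. \]
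By our assumption on $\Delta$, this number tends to infinity with $j$. So $q$ has a bounded orbit, and hence $\{\phi^i(\gamma)\mid i\ge0\}$ is finite. Then $\gamma$ is periodic under $\phi$ and $\gamma p$ is periodic under $F$, so $\gamma p=p$ by Lemma \ref{lem:basic}. As this holds for all $\gamma\in S$, the group $K$ fixes $p$ and is finite.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:model}
Let $\Gamma$ be finitely generated, and let $(X,F)$ be a model of $(\Gamma,\phi)$ with unique global shadowing. Then $\Gamma$ is virtually nilpotent. It acts with finite kernel as an almost-crystallographic group on a nilpotent Lie group $N$, and there is a $\Gamma$-equivariant homeomorphism $X\to N$ which conjugates $F$ to a hyperbolic affine map.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:AB} and \ref{prop:C} and Theorem \ref{thm:alg}, the group $\Gamma$ is virtually nilpotent. Theorem \ref{thm:bieb} provides the action on $N$ and an affine map $\alpha(x)=aL(x)$ such that $(N,\alpha)$ is a model of $(\Gamma,\phi)$. By Lemma \ref{lem:affine} and Lemma \ref{lem:basic}(4), it remains to show that $L$ is hyperbolic.

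Conjugation by $\alpha$ acts on the translations as $L$ followed by an inner automorphism, so it has the same eigenvalues as $L$. By Lemma \ref{lem:poly}, none of them is $1$. Induction on the nilpotency class then shows that $x\mapsto xL(x)^{-1}$ is surjective, so $\alpha$ has a fixed point $x_0$.

Suppose that $L$ is not hyperbolic. Then $\{L^iv\mid i\in\Z\}$ is bounded for some nonzero $v\in\n$, and every point $x_t=x_0\exp(tv)$ has a bounded $\alpha$-orbit. An itinerary $h$ of $x_t$ in the model $(N,\alpha)$ takes finitely many values, and it is an $S$-chain for a finite set $S$ independent of $t$. In $X$ we get $\sh(h)=p$, so $d(p,h_0p)\le C_S$. Hence $h_0$ lies in a finite set independent of $t$. This is impossible, since $x_t$ leaves every compact set as $t\to\infty$.
\end{proof}

For $X=\tM$ the group $\Gamma=\pi_1(M)$ acts freely on $X$, and hence on $N$. The homeomorphism then descends to a conjugacy $M\to\Gamma\backslash N$. This proves that (1) implies (3) in Theorem \ref{thm:main}.

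\section{Applications}\label{sec:appl}

We now complete the proof of Theorem \ref{thm:main}, apply it to Anosov diffeomorphisms, and determine the infra-nilmanifolds which occur.

\subsection{The classification of $\pi_1$-homeomorphisms}

Let $f$ fix the base point of $M$, let $p\in\tM$ lie over it, and let $F$ be the lift fixing $p$.

First assume that $f$ has unique global shadowing. A fixed point exists by Lemma \ref{lem:basic}, and $M$ is aspherical by Theorem \ref{thm:model}. Franks' argument then shows that $f$ is a $\pi_1$-homeomorphism. Indeed, given $g$ and $h$ with based lifts $\tilde g$ and $\tilde h$, the sequences $(\tilde h\tilde g^iy)_i$ are $r$-pseudo-orbits for a fixed $r$. The based lift of any solution $h'$ is at bounded distance from $\tilde h$, so it must send $y$ to the shadow of this sequence. By Lemma \ref{lem:basic}, this rule does define a continuous equivariant map. It covers a solution $h'$, which is homotopic to $h$ by asphericity.

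From now on we assume that $f$ is a $\pi_1$-homeomorphism, and we prove unique global shadowing. The definition only concerns CW complexes, so we first extend it to other compact spaces.

\begin{lemma}\label{lem:asph}
The manifold $M$ is aspherical. The identity is the only $\Gamma$-equivariant continuous map $\tM\to\tM$ which fixes $p$ and commutes with $F$.
\end{lemma}

\begin{proof}
Uniqueness for $Y=[0,1]$ and $g=\mathrm{id}$ shows that every path of fixed points of $f$ starting at the base point is constant. Existence for $Y=S^k$ with $k\ge2$ and $g=\mathrm{id}$ shows that every map $S^k\to M$ is homotopic to a map into the fixed point set, and hence to a constant. So $M$ is aspherical. A map as in the second statement covers a based map which is homotopic to the identity and commutes with $f$, so uniqueness applies.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $\tZ\to Z$ be a principal $\Gamma$-bundle over a compact metrizable space of finite dimension. Let $U$ be a homeomorphism of $\tZ$ with $U(\gamma z)=\phi(\gamma)U(z)$ and with a fixed point $z^*$. Then there is a continuous equivariant map $\tau:\tZ\to\tM$ with $\tau U=F\tau$ and $\tau(z^*)=p$.
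\end{lemma}

\begin{proof}
Let $u$ be the homeomorphism of $Z$ induced by $U$. We extend it to a sphere by a trick of Klee \cite{Kle}. Embed $Z$ in some $\R^k$ with $k\ge1$, and extend $u$ and $u^{-1}$ to continuous maps $a,b:\R^k\to\R^k$. Then
\[ \hat u(v,w)=\big(w+a(v),\;v-b(w+a(v))\big) \]
is a homeomorphism of $\R^{2k}$ which equals $u$ on $Z=Z\times\{0\}$. It extends to the one-point compactification $S^{2k}$.

Since $\tM$ is contractible, $\tM\to M$ is a universal principal $\Gamma$-bundle. So there is an equivariant map $\tilde h:\tZ\to\tM$, and any two such maps are equivariantly homotopic. After composing with a lifted isotopy of $M$, we may assume that $\tilde h(z^*)=p$. Choose an equivariant homotopy $\tilde h_t$ from $\tilde h_0=F\tilde hU^{-1}$ to $\tilde h_1=\tilde h$. The induced homotopy $h_t:Z\to M$ extends to a compact neighborhood $V$ of $Z$ in $S^{2k}$.

There are homeomorphisms $\psi_{y,t}$ of $M$, continuous in $(y,t)\in V\times[0,1]$, with $\psi_{y,0}=\mathrm{id}$ and $\psi_{y,t}(h_0(y))=h_t(y)$. To get them, subdivide $[0,1]$ finely and compose small translations in normal coordinates, cut off by a fixed bump function. Choose a continuous function $\theta:S^{2k}\to[0,1]$ which is $1$ on $Z$ and is supported in the interior of $V$. Let $\tilde\psi_y$ be the lift of $\psi_{y,\theta(y)}$ obtained by lifting the isotopy, and put $\tilde\psi_y=\mathrm{id}$ for $y\notin V$. These maps commute with $\Gamma$, and $\tilde\psi_{[z]}(\tilde h_0(z))=\tilde h(z)$, where $[z]\in Z$ is the image of $z$.

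Define $\tilde g$ on $\tM\times S^{2k}$ and $\iota:\tZ\to\tM\times S^{2k}$ by
\[ \tilde g(x,y)=\big(\tilde\psi_{\hat u(y)}(Fx),\hat u(y)\big),\qquad \iota(z)=(\tilde h(z),[z]). \]
Then $\tilde g\iota=\iota U$ and $\tilde g\gamma=\phi(\gamma)\tilde g$. So $\tilde g$ covers a homeomorphism $g$ of $Y=M\times S^{2k}$ which fixes the image of $\iota(z^*)$, and we take this as base point. The projection $Y\to M$ intertwines $g_*$ and $f_*$, so it is homotopic to a map $h'$ with $fh'=h'g$. If $\tilde h'$ is its based lift, then $\tau=\tilde h'\iota$ has the required properties.
\end{proof}

\begin{proposition}
Every $\pi_1$-homeomorphism has unique global shadowing.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:ext} three times.

\emph{Existence.} Let $S$ be a finite set containing $1$, and let $\tZ\cong\Gamma\times S^\Z$ be the space of $S$-chains. Let $U$ be the shift and $z^*$ the constant chain $1$. The continuous function $d(\tau(g),g_0p)$ is $\Gamma$-invariant, hence bounded. Since $F^i\tau(g)=\tau(U^ig)$, the point $\tau(g)$ is a shadow of $(g_ip)$. Passing to itineraries, every pseudo-orbit has a shadow.

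\emph{Uniqueness for homoclinic points.} Suppose that there are $q_i\in\Gamma p$ such that $d(F^ix,q_i)$ and $d(F^ix',q_i)$ tend to $0$ as $|i|\to\infty$. We claim that $x=x'$. This is clear if both points lie in the uniformly discrete $F$-invariant set $\Gamma p$, so assume that $x\notin\Gamma p$.

The image of $x$ in $M$ is then not periodic, and its orbit converges to the base point in both directions. So the points $\gamma F^ix$ are pairwise distinct, and together with $\Gamma p$ they form a closed set $A$. Define $\beta:A\to\tM$ by $\beta(\gamma F^ix)=\gamma F^ix'$ and $\beta(\gamma p)=\gamma p$. This map is continuous and equivariant, commutes with $F$, and moves points by a bounded distance.

Let $\tZ$ be obtained by attaching one copy of $\tM$ to a second copy along $\beta$. The action of $\Gamma$ on $\tZ$ is free and properly discontinuous. The quotient is compact and metrizable, and it is finite-dimensional, being the union of a copy of $M$ and an open subset of $M$. The two copies of $F$ define $U$, and we take $z^*=p$. By Lemma \ref{lem:asph}, the resulting map $\tau$ is the identity on each copy of $\tM$. Since $x$ in the first copy is identified with $x'$ in the second, we get $x=x'$.

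\emph{Uniqueness in general.} Suppose that $\sup_id(F^ix,F^ix')<\infty$, and let $r$ be this number plus $\diam M$. Let $\tZ\subset\tM^\Z$ be the closed set of $r$-pseudo-orbits $z$ with $z_{i+1}\neq Fz_i$ for at most two indices $i$. The group acts by $(\gamma z)_i=\phi^i(\gamma)z_i$. This action is free, properly discontinuous and cocompact, because $z\mapsto z_0$ is proper and equivariant. Moreover, $\tZ$ is a countable union of closed sets which embed in $\tM^3$, so it has finite dimension. Apply Lemma \ref{lem:ext} with the shift $U$ and the constant sequence $z^*=(p)$. By Lemma \ref{lem:asph}, the map $\tau$ sends the orbit of any point $y$ to $y$.

For each $m\in\Z$ choose $q_m\in\Gamma p$ within $\diam M$ of $F^mx$. For $m\ge1$ define $z^m\in\tZ$ by
\[ z^m_i=\begin{cases}F^{i+m}q_{-m}&\text{if } i<-m,\\ F^ix&\text{if } -m\le i<m,\\ F^{i-m}q_m&\text{if } i\ge m.\end{cases} \]
Define $w^m\in\tZ$ in the same way with $x'$ in place of $x$, keeping the same points $q_{\pm m}$. For $|i|>m$ write $z^m_i=w^m_i=\gamma_ip$. As $|i|\to\infty$, both $\gamma_i^{-1}U^iz^m$ and $\gamma_i^{-1}U^iw^m$ converge to $z^*$. Hence the distances from $F^i\tau(z^m)$ and $F^i\tau(w^m)$ to $\gamma_ip$ tend to $0$, and $\tau(z^m)=\tau(w^m)$ by the previous step. As $m\to\infty$, the sequences $z^m$ and $w^m$ converge to the orbits of $x$ and $x'$. So $x=x'$.
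\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\subsection{Anosov diffeomorphisms}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
The bound is necessary by Theorem \ref{thm:main} and Lemma \ref{lem:basic}. Conversely, assume that it holds. Since $C(0)=0$, shadows are unique and Lemma \ref{lem:exp} applies. So two orbits in $\tM$ which stay at bounded distance in forward time are forward asymptotic, and therefore lie on the same lifted stable leaf $W^s$. The same holds for backward time and the unstable leaves $W^u$.

Let $\mathcal E$ be the set of pairs $(x,y)\in\tM\times\tM$ with $W^u(x)\cap W^s(y)\ne\emptyset$. It contains the diagonal, and it is open because the two foliations are continuous and transverse. To see that it is closed, let $(x_k,y_k)\to(x,y)$ and $z_k\in W^u(x_k)\cap W^s(y_k)$, and put $r=\sup_kd(x_k,y_k)$. The point $z_k$ is a shadow of the $r$-pseudo-orbit which follows $x_k$ for $i<0$ and $y_k$ for $i\ge0$. So its orbit stays within $C(r)$ of that pseudo-orbit. Hence $(z_k)$ has a limit point, which lies in $W^u(x)\cap W^s(y)$ by the first paragraph. By connectedness, $\mathcal E=\tM\times\tM$.

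Now let $(x_i)$ be any $r$-pseudo-orbit. Keep its terms for $|i|\le m$ and continue by true orbits in both directions. Since every unstable leaf meets every stable leaf, the resulting $r$-pseudo-orbit has a shadow $y_m$. Then $d(F^iy_m,x_i)\le C(r)$ for $|i|\le m$, so a limit point of $(y_m)$ is a shadow of $(x_i)$. Thus $f$ has unique global shadowing, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The infra-nilmanifolds which occur}

The proof of Theorem \ref{thm:which} is independent of Sections \ref{sec:entropy} and \ref{sec:main}. The construction of Anosov automorphisms from algebraic units and gradings with a Galois action is due to Payne \cite{Pay} and Der\'e \cite{Der16}. We show that a single derivation records exactly when it can be carried out.

\begin{proof}[Proof of Theorem \ref{thm:which}]
Consider a derivation or an automorphism of $\n^\Q$ which commutes with $\rho(H)$. Let $E\subset\C$ be a finite Galois extension of $\Q$ containing its eigenvalues, and let $c\in G=\Gal(E/\Q)$ be complex conjugation. Let $A$ be the group generated by the eigenvalues, under addition for a derivation and under multiplication for an automorphism. The generalized eigenspaces $\n_x$ form a $\rho(H)$-invariant grading of $\n^\Q\otimes E$ by $A$, and $\sigma(\n_x)=\n_{\sigma x}$ for $\sigma\in G$.

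Let $\theta$ be a $G$-equivariant homomorphism from $A$ to $E^*$ or to $(E,+)$. Multiplication by $\theta(x)$ on $\n_x$ is then an automorphism or a derivation, respectively. It commutes with $\rho(H)$, and it is defined over $\Q$ because it commutes with $G$.

First start from a derivation with no eigenvalue of rational real part. For a unit $u$ of the ring of integers of $E$ and $l\in\Hom(A,\Z)$, put
\[ \theta(x)=\prod_{\sigma\in G}\sigma(u)^{\,l(\sigma^{-1}x)}. \]
This is equivariant and defines an integer-like automorphism. For an eigenvalue $x$, the expression
\[ b_x(u,l)=\log|\theta(x)|=\sum_{\sigma\in G}l(\sigma^{-1}x)\log|\sigma(u)| \]
is additive in $u$ and in $l$. By Dirichlet's unit theorem, the vectors $(\log|\sigma(u)|)_\sigma$ span the space of all $a\in\R^G$ with $a_{c\sigma}=a_\sigma$ and $\sum_\sigma a_\sigma=0$. In terms of the standard basis $(e_\sigma)$, this space contains $e_1+e_c-e_\tau-e_{c\tau}$ for every $\tau\in G$. If $b_x$ vanished identically, we would get $x+\bar x=\tau^{-1}(x+\bar x)$ for all $\tau$, because $A$ is free abelian. Then $x$ would have rational real part. So the finitely many $b_x$ are nonzero polynomial functions on a lattice, and some $(u,l)$ makes all of them nonzero. The corresponding automorphism is hyperbolic, and Theorem \ref{thm:DV} applies.

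Conversely, start from a hyperbolic integer-like automorphism given by Theorem \ref{thm:DV}. For each eigenvalue $x$, the element $x\bar x\in A$ has infinite order. Choose $l\in\Hom(A,\Z)$ which is nonzero on all these elements. Let $(\sigma(\xi))_{\sigma\in G}$ be a normal basis of $E$, and put
\[ \theta(x)=\sum_{\sigma\in G}l(\sigma^{-1}x)\,\sigma(\xi). \]
This is equivariant and defines a derivation. Twice the real part of $\theta(x)$ is $\theta(w)$, where $w=x\bar x$. If this number were rational, all coefficients $l(\sigma^{-1}w)$ would be equal. Their sum is $0$, because the norm of the unit $w$ is $\pm1$. This contradicts $l(w)\ne0$.

It remains to give the algorithm. The derivations commuting with $\rho(H)$ form a rational vector space $\mathfrak d$, which is computed by linear algebra. Consider the homogeneous rational polynomial
\[ P(D,t)=\det(2t-D\otimes1-1\otimes D),\qquad D\in\mathfrak d. \]
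For real $D$, the real parts of the eigenvalues of $D$ are among its roots in $t$. Factor $P$ over $\Q$ into a constant and irreducible polynomials which are monic in $t$. Let $t-\ell_1(D),\dots,t-\ell_k(D)$ be the factors of degree one. Let $\mathcal O$ be the open set of all $D\in\mathfrak d\otimes\R$ having no eigenvalue with real part in $\{\ell_1(D),\dots,\ell_k(D)\}$.

A derivation as in the theorem lies in $\mathcal O$. Conversely, suppose that $\mathcal O\ne\emptyset$. By Hilbert's irreducibility theorem, the rational $D$ for which the remaining factors stay irreducible in $t$ are dense in $\mathfrak d\otimes\R$, see \cite[Chapter 9]{Lan}. For such a $D$ in $\mathcal O$, the only rational roots of $P(D,t)$ are the $\ell_i(D)$, so no eigenvalue has rational real part. The condition of the theorem is thus equivalent to $\mathcal O\neq\emptyset$. This is a first-order statement about the real field, so it is decidable by Tarski's theorem.
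\end{proof}

\begin{example}
A derivation of the rational Heisenberg algebra acts on the center by a rational number, so no infra-nilmanifold with this Lie algebra has an Anosov diffeomorphism. Now regard the Heisenberg algebra over $\Q(\sqrt2)$ as a rational Lie algebra of dimension $6$. The derivation which multiplies the two generators by $\sqrt2$ has eigenvalues $\pm\sqrt2$ and $\pm2\sqrt2$, so the corresponding nilmanifolds do have one. This recovers the dependence on the rational form discussed in \cite[Section 6]{DeM}.
\end{example}

\section{Open questions}\label{sec:open}

An Anosov diffeomorphism has \emph{global product structure} if every stable leaf in $\tM$ meets every unstable leaf exactly once. Carvalho \cite{Car} showed that this is equivalent to a unique shadowing property for sequences whose jumps tend to zero at both ends. Theorem \ref{thm:main} needs shadows for all bounded jumps. The problem of whether global product structure suffices for the classification, left open in \cite{Ham}, is therefore equivalent to the following.

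\begin{QN}
Does every Anosov diffeomorphism with global product structure have unique global shadowing?
\end{QN}

Uniqueness of shadows cannot be dropped from Theorem \ref{thm:main}, since on a simply connected closed manifold every point is a shadow of every sequence. On the other hand, the proof of condition (A) only uses their existence, so existence alone makes the fundamental group amenable.

\begin{QN}
Let $f$ be a homeomorphism of a closed manifold $M$ such that every pseudo-orbit in $\tM$ has a shadow. Is $\pi_1(M)$ virtually nilpotent?
\end{QN}

\end{document}
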